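\documentclass[a4paper]{amsart}

\usepackage{amssymb,url,hyperref}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Collisions of cone points]{Collisions of cone points and the Charney--Davis conjecture for braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cone loci with cone angles more than $\pi$ may collide in a deformation,
and this obstructs the known approach to global rigidity of cone structures.
A collision of $n$ cone points is modeled on
Thurston's space of Euclidean cone structures on the plane.

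In this paper, we prove that the completed space of marked cone structures on the plane is $\CAT(0)$,
for any number of cone points and any cone angles less than $2\pi$ that allow them to merge.
Letting the angles tend to $2\pi$,
we obtain Allcock's conjecture on reflection arrangements
and the Charney--Davis conjecture on Deligne complexes
for the types $A_n$ and $B_n$ in all ranks.
The proof shows that a suitable deformation with decreasing cone angles
contracts the space of cone structures.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

A cone-manifold is a manifold with a metric of constant curvature
that has cone-type singularities in codimension two.
Its \textit{ramification} is the metric completion of the universal cover of the non-singular part.
We use the same term for the completed universal cover of the complement of
a hyperplane arrangement in a Hermitian vector space.

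Hyperbolic cone structures on a link in a 3-manifold are locally rigid for cone angles at most $2\pi$,
by Hodgson and Kerckhoff~\cite{HK}.
Kojima~\cite{Ko} proved global rigidity for cone angles at most $\pi$ by decreasing the angles to zero.
Yoshida~\cite{Yo} showed that for larger angles
such a deformation can end in a collision of cone loci.
One may try to continue with the loci pressed against each other.
Li and Xiang~\cite{LX} carried out a continuation of this kind for convex polyhedra.
For cone loci, which can be braided, a basic question arises:
if many loci are allowed to touch but not to cross, is their taut position unique?
We answer this question in the model of nearly parallel loci.

Let $n \geq 2$, and let $\mu = (\mu_1, \dots, \mu_n)$ satisfy
\[
\mu_i > 0, \qquad \nu := \mu_1 + \dots + \mu_n < 1.
\]
Let $V = \C^n / \C(1, \dots, 1)$,
and let $V^\circ$ be the complement of the hyperplanes $z_i = z_j$.
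For $z \in V$, put
\[
\omega_z = \prod_{i=1}^n (w - z_i)^{-\mu_i} \, dw .
\]
For $z \in V^\circ$, the metric $|\omega_z|^2$ is a Euclidean cone structure on the plane
with cone angles $\theta_i = 2\pi(1 - \mu_i)$.
The condition $\nu < 1$ says that all the cone points can merge into one,
of angle $2\pi(1-\nu)$.
Outside a compact set, the structure is isometric to the cone of this angle,
and its area falls short of that of the cone by
\begin{equation}
\label{eq:area}
A(z) = \lim_{R \to \infty} \int_{|w| < R}
\Bigl( |w|^{-2\nu} - \prod_i |w - z_i|^{-2\mu_i} \Bigr) \, d^2 w .
\end{equation}
The function $A$ is the potential of a flat K\"ahler metric $g_\mu$ on $V^\circ$.
This metric makes $V$ a Euclidean cone-manifold with cone angles less than $2\pi$.
These spaces describe the collisions in Thurston's moduli spaces of convex polyhedra~\cite{Th};
see also Couwenberg, Heckman, and Looijenga~\cite{CHL}.

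Let $\widetilde V_\mu$ denote the ramification of $(V, g_\mu)$.
It is the space of marked cone structures, completed by the collisions.
A path in $\widetilde V_\mu$ traces out a braid of $n$ cone loci that may touch,
and we regard the braid as taut if the path is a local geodesic.
The following theorem is the main result.

\begin{thm}
\label{thm:main}
The space $\widetilde V_\mu$ is $\CAT(0)$ for every $n$ and $\mu$ as above.
In particular, any two marked cone structures are joined by a unique local geodesic.
\end{thm}

Panov and Petrunin~\cite{PP} conjectured that
a non-negatively curved Euclidean polyhedral space has $\CAT(0)$ ramification
if its non-singular part is aspherical.
They verified this in low-dimensional cases, which include $n = 3$ above.
Theorem~\ref{thm:main} verifies it for all of Thurston's cones.
The limit $\theta_i \to 2\pi$ is the subject of two older conjectures.

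\begin{conj}[Allcock~\cite{Al}]
\label{conj:allcock}
The ramification of the complexified reflection arrangement of a finite Coxeter group is $\CAT(0)$.
\end{conj}

\begin{conj}[Charney and Davis~\cite{CD}]
\label{conj:cd}
The spherical Deligne complex of an Artin group of finite type is $\CAT(1)$.
\end{conj}

We recall the definition of this complex in Section~\ref{section:loop}.
Charney and Davis showed that Conjecture~\ref{conj:cd} makes the Moussong metric
on the Deligne complex of an arbitrary Artin group $\CAT(0)$,
and they proved the conjecture in rank two.
Charney~\cite{Ch} proved it for the type $A_3$, which is the four-strand braid group,
and Goldman and Herron~\cite{GH} proved it for the type $B_3$.
To our knowledge, both conjectures have been open for braid groups in general.

\begin{thm}
\label{thm:flat}
Give $\C^k$ the metric $\sum_j m_j |dx_j|^2$ with $m_j > 0$.
The ramification of each of the following arrangements is $\CAT(0)$:
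\begin{enumerate}
\item the hyperplanes $x_i = x_j$;
\item the hyperplanes given by $x_j = 0$ and $x_i^q = x_j^q$, for a fixed integer $q \geq 2$.
\end{enumerate}
In particular, Conjecture~\ref{conj:allcock} holds for the types $A_n$ and $B_n$ for all $n$.
\end{thm}

\begin{thm}
\label{thm:deligne}
Conjecture~\ref{conj:cd} holds for the types $A_n$ and $B_n$ for all $n$.
Consequently, the Moussong metric on the Deligne complex of an Artin group is $\CAT(0)$
if each irreducible standard parabolic subgroup of finite type has type $A_n$, $B_n$, or $I_2(m)$.
\end{thm}

We do not settle global rigidity of 3-dimensional hyperbolic cone structures.
That problem also involves collisions of loci that are far from parallel.
We do not treat the other finite Coxeter groups either.

Our strategy is modeled on Kojima's: we decrease the cone angles until the problem becomes easy.
We multiply all the $\mu_i$ by a common factor, so that $\nu$ tends to $1$.
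The key point is that $A$ is an average of powers of positive Hermitian forms.
Using this and Moser's method~\cite{Mo},
we move the cone points so that they never collide and no distance in $V$ increases.
The unit sphere of $V$ then shrinks to a point.
A continuity argument in the spirit of Bowditch~\cite{Bow}
shows that its ramification was $\CAT(1)$ from the start.

\section{Euclidean cone structures on the plane}
\label{section:plane}

Write $\mu_i = \nu m_i$ and $\beta = 1 - \nu$, so that $\sum_i m_i = 1$.
For $t$ in the open simplex $\{ t_i > 0, \ \sum_i t_i = 1 \}$,
define a positive definite Hermitian form on $V$ by
\[
Q_t(u, v) = \sum_{i<j} t_i t_j (u_i - u_j) \overline{(v_i - v_j)},
\qquad Q_t(u) = Q_t(u,u).
\]
Let $\E$ denote the average over $t$ for the Dirichlet distribution,
whose density is proportional to $\prod_i t_i^{\mu_i - 1}$.

\begin{prop}
\label{prop:average}
It holds that
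\[
A(z) = \frac{\pi}{\beta} \, \E \bigl[ Q_t(z)^\beta \bigr].
\]
\end{prop}
\begin{proof}
The classical Dirichlet (or Feynman parameter) formula states that
$\prod_i p_i^{-\mu_i} = \E [ ( \sum_i t_i p_i )^{-\nu} ]$ for $p_i > 0$.
Take $p_i = |w - z_i|^2$, and put $c_t = \sum_i t_i z_i$.
Then $\sum_i t_i p_i = |w - c_t|^2 + Q_t(z)$.
Uniformly in $t$, we have
\[
\int_{|w|<R} \bigl( |w - c_t|^2 + Q_t(z) \bigr)^{-\nu} d^2 w
= \frac{\pi}{\beta} \bigl( R^{2\beta} - Q_t(z)^\beta \bigr) + O(R^{-2\nu}).
\]
Indeed, this is a direct calculation for the disk centered at $c_t$,
and moving the center has no first order effect by symmetry.
The assertion follows from (\ref{eq:area}).
\end{proof}

Thus $A$ is continuous, it is positive on $V \setminus \{0\}$,
and $A(\lambda z) = |\lambda|^{2\beta} A(z)$.
Subscripts $u$ and $\bar u$ will denote
holomorphic and antiholomorphic derivatives in a constant direction $u \in V$.
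The metric is $g(u,u) = A_{u \bar u}$.
For $z \in V^\circ$ and $u \in V$, define functions of $t$ by
\[
a = \frac{Q_t(u,z)}{Q_t(z)}, \qquad
b = \frac{Q_t(u - az)}{Q_t(z)} = \frac{Q_t(u)}{Q_t(z)} - |a|^2 \geq 0 .
\]
They are bounded, since $Q_t(u)/Q_t(z) \leq \max_{i<j} |u_i - u_j|^2 / |z_i - z_j|^2$.
Put
\[
\langle f \rangle = \frac{\E [ f \, Q_t(z)^\beta ]}{\E [ Q_t(z)^\beta ]} .
\]
Differentiating the formula of Proposition~\ref{prop:average}, we obtain
\begin{equation}
\label{eq:derivatives}
A_u = \beta A \langle a \rangle, \qquad
A_{uu} = - \beta \nu A \langle a^2 \rangle, \qquad
g(u,u) = \beta A \bigl\langle b + \beta |a|^2 \bigr\rangle .
\end{equation}
In particular, $g$ is positive definite, and
\begin{equation}
\label{eq:compare}
\pi \beta \, \E \bigl[ Q_t(z)^{-\nu} Q_t(u) \bigr]
\leq g(u,u) \leq
\pi \, \E \bigl[ Q_t(z)^{-\nu} Q_t(u) \bigr].
\end{equation}

The next two propositions are essentially contained in \cite{CHL, Th}.
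We include proofs, because we need the dependence on $\nu$.
At $z \in V^\circ$, define a product on $V$ by
\[
(u * v)_i = \sum_{j \neq i} m_j \frac{(u_i - u_j)(v_i - v_j)}{z_i - z_j}.
\]
It depends on $m$ but not on $\nu$.

\begin{prop}
\label{prop:flat}
It holds that
\begin{equation}
\label{eq:epd}
A_{uv} + \nu A_{u * v} = 0 .
\end{equation}
The metric $g$ is flat, and the Hessian of a real function $f$ is given by
\begin{equation}
\label{eq:hess}
\Hess f (u,u) = 2 f_{u \bar u} + 2 \re ( f_{uu} + \nu f_{u*u} ).
\end{equation}
Moreover, $g$ is a cone metric with radius $r = \sqrt{A}$,
and $r \partial_r$ generates the flow $z \mapsto e^{s/\beta} z$.
\end{prop}
\begin{proof}
Regard $h = \prod_i |w - z_i|^{-2\mu_i}$ as a distribution in $w$,
and write $\partial_i = \partial / \partial z_i$.
Then $(w - z_i) \partial_i h = \mu_i h$.
Hence for $i \neq j$,
\[
(z_i - z_j) \partial_i \partial_j h = \mu_j \partial_i h - \mu_i \partial_j h .
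\]
By (\ref{eq:area}), the function $A$ satisfies the same equation.
This is (\ref{eq:epd}) for two distinct coordinate vectors.
The general case follows, since the coordinate vectors sum to zero in $V$.

Taking an antiholomorphic derivative of (\ref{eq:epd}),
we see that the Levi-Civita connection of the K\"ahler metric $g$
is $\nabla_u v = - \nu \, u * v$ for constant $u$ and $v$.
This gives (\ref{eq:hess}).
The Christoffel symbols are holomorphic, so $g$ is flat.
Finally, $\Hess A = 2g$,
and homogeneity gives $A_{u \bar z} = \beta A_u$.
Hence $\grad A = 2z/\beta$ and $|\grad A|^2 = 4A$, which proves the last assertion.
\end{proof}

A point $p \in V \setminus \{0\}$ determines a partition $P$ of $\{1, \dots, n\}$
into at least two \textit{clusters} $I$ of coinciding points.
Let $(V_I, A_I)$ be the space and the potential for the weights $(\mu_i)_{i \in I}$,
where $V_I$ is a point if $|I| = 1$.
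Put $\nu_I = \sum_{i \in I} \mu_i$ and $\beta_I = 1 - \nu_I$.
Let $(V_P, A_P)$ be the space and the potential for the weights $(\nu_I)_{I \in P}$.
We regard $p$ also as a point of $V_P^\circ$.

\begin{prop}
\label{prop:product}
Fix $m$, $p$, and $\nu_1 \in (0,1)$.
For $\nu$ near $\nu_1$, there is a biholomorphic map $z \mapsto (z', (\zeta_I)_I)$
from a fixed neighborhood of $p$ onto a neighborhood of $(p, 0)$ in $V_P^\circ \times \prod_I V_I$ such that
\[
A(z) = A_P(z') + \sum_I A_I(\zeta_I).
\]
It depends analytically on $\nu$.
For $i, j \in I$, the condition $z_i = z_j$ is equivalent to $(\zeta_I)_i = (\zeta_I)_j$.
\end{prop}
\begin{proof}
Fix a small round annulus around a cluster $I$ of $p$, which we place at $w = 0$.
For $z$ near $p$, we have $\omega_z = w^{-\nu_I} f(w) \, dw$ with $f$ holomorphic on the annulus.
Since $\nu_I$ is not an integer,
termwise integration gives a primitive $w^{\beta_I} F(w)$ with $F$ holomorphic on the annulus.
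Put $\xi = w (\beta_I F)^{1/\beta_I}$, so that $\omega_z = \xi^{-\nu_I} d\xi$.
For $z = p$, the function $\xi$ is a local coordinate at $0$.
Hence for $(z, \nu)$ near $(p, \nu_1)$, it embeds a slightly smaller annulus in the $\xi$-plane,
and it depends holomorphically on $(z, \nu)$.

Cut the $w$-plane along these annuli.
Fill the outer piece with the inner pieces of the $\xi$-planes,
and extend each inner piece by the outer piece of its $\xi$-plane.
After adding the points at infinity, we obtain holomorphic families of Riemann spheres.
Such a family is locally trivial.
Choose on each sphere a coordinate asymptotic at infinity to $w$ or $\xi$, respectively.
The glued forms are determined by their exponents and their asymptotics,
so they equal $\omega_{z'}$ and $\omega_{\zeta_I}$
for some $z'$ and $\zeta_I$ depending holomorphically on $(z, \nu)$.
The reverse surgery gives the inverse map.
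The surgery increases the area by $A_I(\zeta_I)$ at the cluster $I$, which gives the formula.
\end{proof}

To treat the type $B_n$, we also consider symmetric cone structures.
Let $q \geq 2$ and $n = qk + 1$.
The configurations consisting of $0$ and the points $e^{2\pi \sqrt{-1} \, l/q} x_j$,
for $1 \leq j \leq k$ and $1 \leq l \leq q$, form a subspace of $V$ isomorphic to $\C^k$.
If the weights do not depend on $l$, we call it a \textit{symmetric subspace}.
It is the fixed point set of a linear map preserving $A$,
namely a rotation composed with a relabeling.

From now on, $W$ denotes either $V$ or a symmetric subspace.
Put $W^\circ = W \cap V^\circ$ and $S_\mu = \{ z \in W^\circ \mid A(z) = 1 \}$.
Let $\widetilde W_\mu$ and $\widetilde S_\mu$ be the completed universal covers of $W^\circ$ and $S_\mu$.
By Proposition~\ref{prop:flat}, the space $\widetilde W_\mu$ is the Euclidean cone over $\widetilde S_\mu$.
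By Berestovskii's theorem~\cite[II.3.14]{BH},
it is $\CAT(0)$ if and only if $\widetilde S_\mu$ is $\CAT(1)$.

\begin{prop}
\label{prop:local}
Suppose that all the spaces of the form $\widetilde W'_{\mu'}$ with $\dim W' < \dim W$ are $\CAT(0)$.
Then $\widetilde S_\mu$ is locally $\CAT(1)$ and simply connected.
\end{prop}
\begin{proof}
Let $p \in W \setminus \{0\}$.
By Proposition~\ref{prop:product}, near $p$ the space $W$ is isometric to
the product of a non-singular flat space and lower-dimensional spaces $W'$.
For a symmetric subspace, we perform the surgery equivariantly.
Then the central cluster contributes a symmetric subspace,
and each other orbit of clusters contributes a copy of $V_I$ with its metric multiplied by $q$.

Let $U$ be a small product neighborhood of $p$.
The inclusion of $U \cap W^\circ$ into the complement of the hyperplanes through $p$
is a homotopy equivalence, and it factors through $W^\circ$.
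Hence $\pi_1(U \cap W^\circ)$ injects into $\pi_1(W^\circ)$.
It follows that near a point over $p$, the space $\widetilde W_\mu$
is isometric to the product of a flat space and the ramifications of the $W'$.
Thus it is locally $\CAT(0)$ away from the apex, and $\widetilde S_\mu$ is locally $\CAT(1)$.

A small ball in $\widetilde S_\mu$ is contractible,
and its non-singular part is connected and dense.
Hence any loop is homotopic into the non-singular part of $\widetilde S_\mu$,
which is simply connected.
\end{proof}

\section{A contraction with decreasing cone angles}
\label{section:flow}

Fix $m$, and let $\nu$ vary in $(0,1)$.
All the cone angles decrease as $\nu$ increases.
We write $g_\nu$ and $S_\nu$ for $g_{\nu m}$ and $S_{\nu m}$.

\begin{thm}
\label{thm:contraction}
For $0 < \nu \leq \nu' < 1$, there are diffeomorphisms $\varphi_{\nu' \nu} \colon S_\nu \to S_{\nu'}$
such that $\varphi_{\nu'' \nu'} \circ \varphi_{\nu' \nu} = \varphi_{\nu'' \nu}$ and
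\[
\Bigl( \frac{1 - \nu'}{1 - \nu} \Bigr)^2 g_\nu \leq \varphi_{\nu' \nu}^* \, g_{\nu'} \leq g_\nu .
\]
For fixed $\nu$, the Lipschitz constant of $\varphi_{\nu' \nu}$ tends to zero as $\nu' \to 1$.
\end{thm}

A dot denotes the derivative in $\nu$ at a fixed point $z$.
Define a time-dependent vector field on $V^\circ$ by
\[
X = - \frac14 \grad \Bigl( \dot A + \frac{A}{\beta} \Bigr),
\]
where the gradient is taken for $g_\nu$.
Let $D = \partial_\nu + \mathcal L_X$ denote the derivative along its flow.

\begin{lem}
\label{lem:monotone}
It holds that $DA = 0$ and
\[
(Dg)(u,u) = - A \bigl\langle b + 2 \beta (\im a)^2 \bigr\rangle .
\]
In particular, $-2g/\beta \leq Dg \leq 0$.
\end{lem}
\begin{proof}
Differentiating $A(\lambda z) = |\lambda|^{2\beta} A(z)$ in $\nu$,
we obtain $r \partial_r \dot A = 2 \dot A - 2A/\beta$.
Since $\grad A = 2 r \partial_r$, we have
\[
XA = - \frac12 \, r \partial_r \Bigl( \dot A + \frac{A}{\beta} \Bigr) = - \dot A .
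\]
Next, differentiate (\ref{eq:epd}) in $\nu$.
Using (\ref{eq:epd}) again and (\ref{eq:derivatives}), we obtain
\[
\dot A_{uu} + \nu \dot A_{u*u} = - A_{u*u} = \frac{A_{uu}}{\nu} = - \beta A \langle a^2 \rangle .
\]
Hence $\Hess \dot A (u,u) = 2 \dot g(u,u) - 2 \beta A \re \langle a^2 \rangle$ by (\ref{eq:hess}).
Since $\mathcal L_X g = - \frac12 \Hess \dot A - g/\beta$, it follows that
\[
(Dg)(u,u) = \beta A \re \langle a^2 \rangle - \frac{g(u,u)}{\beta}
= - A \bigl\langle b + \beta ( |a|^2 - \re a^2 ) \bigr\rangle .
\]
This is the asserted formula.
The inequalities follow by comparing it with (\ref{eq:derivatives}).
\end{proof}

The next lemma says that cone points do not collide in this deformation.

\begin{lem}
\label{lem:complete}
Every integral curve of $X$ in $V^\circ$ is defined for all $\nu \in (0,1)$.
\end{lem}
\begin{proof}
Suppose that an integral curve $z(\nu)$ cannot be continued to a time $\nu_1 \in (0,1)$,
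forward or backward.
Since $A$ is constant along it, the curve is bounded and stays away from $0$ as $\nu \to \nu_1$.

We first show that it converges.
By Proposition~\ref{prop:average},
\[
\dot A_u = A \bigl\langle (\beta \psi - 1) a \bigr\rangle, \qquad
\psi = c(\nu) + \sum_i m_i \log t_i - \log Q_t(z),
\]
where $c(\nu)$ is a smooth function.
For bounded $z$ and for $\nu$ near $\nu_1$,
the quantity $\E [ \psi^2 Q_t(z)^\beta ]$ is bounded.
Since $\beta^2 A \langle |a|^2 \rangle \leq g(u,u)$,
the Cauchy--Schwarz inequality shows that $g(X,X)$ is bounded.
By (\ref{eq:compare}), on a bounded set $g$ dominates a constant Hermitian metric.
Hence $z(\nu)$ converges to a point $p \neq 0$, and necessarily $p \notin V^\circ$.

We use the coordinates of Proposition~\ref{prop:product} near $p$.
Define $\rho > 0$ on $V^\circ$ near $p$ by $\rho^2 = \sum_I A_I(\zeta_I)$.
Then $|\grad \rho| = 1$, and the gradient lines of $\rho$ are the rays
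\[
\bigl( z', ( s^{1/\beta_I} \zeta_I )_I \bigr), \qquad 0 < s \leq 1,
\]
along which $\rho$ is proportional to $s$.
Applying $D$ to the identity $|\grad \rho|^2 = 1$, we obtain
\begin{equation}
\label{eq:eikonal}
| \partial_\rho (D\rho) | = \frac12 \bigl| (Dg)(\grad \rho, \grad \rho) \bigr| \leq \frac{1}{\beta} .
\end{equation}

We claim that $D\rho \to 0$ as $s \to 0$ along each ray, for fixed $\nu$.
We have
\[
D(\rho^2) = \partial_\nu (\rho^2) - \frac12 \, s \partial_s \Bigl( \dot A + \frac{A}{\beta} \Bigr),
\qquad A = A_P(z') + \rho^2 .
\]
The function $A_P(z')$ is smooth in $(z, \nu)$ on a full neighborhood of $(p, \nu_1)$.
Hence its contribution to $D(\rho^2)$ is $O(\sum_I s^{1/\beta_I}) = o(s)$.
Next,
\[
\partial_\nu (\rho^2) = \sum_I \bigl( \dot A_I (\zeta_I) + dA_I (\partial_\nu \zeta_I) \bigr).
\]
The locus $\zeta_I = 0$ does not depend on $\nu$,
so the holomorphic map $\partial_\nu \zeta_I$ vanishes on it.
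By the homogeneity of $A_I$,
both $\partial_\nu(\rho^2)$ and $s \partial_s \partial_\nu (\rho^2)$ are $O(s^2 |\log s|)$ along the ray.
Therefore $D(\rho^2) = o(s)$, which proves the claim.

Integrating (\ref{eq:eikonal}) along the rays, we obtain $|D\rho| \leq \rho/\beta$ near $(p, \nu_1)$.
Hence $\rho$ cannot tend to zero along $z(\nu)$ as $\nu \to \nu_1$.
This is a contradiction.
\end{proof}

\begin{lem}
\label{lem:variance}
There is a constant $C$ depending only on $m$ such that
\[
\bigl\langle | a - \langle a \rangle |^2 \bigr\rangle \leq C \langle b \rangle
\]
for all $z \in V^\circ$ and $u \in V$, provided that $\beta$ is sufficiently small.
\end{lem}
\begin{proof}
Let $y_i$ be independent real random variables
with densities proportional to $\exp ( \mu_i y - e^{y} )$.
Then $t_i = e^{y_i} / \sum_j e^{y_j}$ has the Dirichlet distribution.
A log-concave probability measure on the line satisfies the Poincar\'e inequality
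with a constant bounded by a universal multiple of its variance~\cite{Bob},
and this inequality passes to products.
Hence there is $C_0 = C_0(m)$ such that for $\nu \geq 1/2$,
\[
\E |f|^2 \leq C_0 \, \E | \nabla_y f |^2 \quad \text{whenever } \E f = 0 .
\]

Put $\tilde z_i = z_i - \sum_j t_j z_j$, and define $\tilde u_i$ similarly,
so that $Q_t(u,z) = \sum_i t_i \tilde u_i \overline{\tilde z_i}$.
Writing $Q = Q_t(z)$, we calculate
\[
\frac{\partial \log Q}{\partial y_i} = \frac{t_i |\tilde z_i|^2}{Q} - t_i, \qquad
\frac{\partial a}{\partial y_i} = \frac{t_i (\tilde u_i - a \tilde z_i) \overline{\tilde z_i}}{Q} .
\]
The numbers $t_i |\tilde z_i|^2 / Q$ are non-negative and sum to $1$.
Hence $|\nabla_y \log Q|^2 \leq 2$ and $|\nabla_y a|^2 \leq b$.
Take $f = (a - c) Q^{\beta/2}$, where $c \in \C$ is chosen so that $\E f = 0$.
Then
\[
\langle |a - c|^2 \rangle \leq 2 C_0 \langle b \rangle + C_0 \beta^2 \langle |a - c|^2 \rangle .
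\]
If $C_0 \beta^2 \leq 1/2$, the assertion follows with $C = 4 C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
The field $X$ is invariant under the linear map defining a symmetric subspace,
so it is tangent to $W^\circ$.
By Lemmas~\ref{lem:monotone} and \ref{lem:complete},
its flow gives diffeomorphisms $\varphi_{\nu' \nu}$ satisfying the two inequalities.

Let $u$ be tangent to $S_\nu$.
Then $A = 1$, and $\re \langle a \rangle = 0$ by (\ref{eq:derivatives}).
For sufficiently small $\beta$,
Lemma~\ref{lem:variance} gives $\beta \langle (\re a)^2 \rangle \leq \langle b \rangle$.
Hence
\[
\frac{g(u,u)}{\beta} = \bigl\langle b + \beta (\re a)^2 + \beta (\im a)^2 \bigr\rangle
\leq \bigl\langle 2b + \beta (\im a)^2 \bigr\rangle \leq - 2 (Dg)(u,u).
\]
Since $\int^1 d\nu / (1 - \nu)$ diverges, the Lipschitz constant tends to zero.
\end{proof}

\section{Short loops in the ramification}
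\label{section:loop}

A loop is \textit{short} if its length is less than $2\pi$.
Our spaces are not locally compact, so we use the following forms of two globalization theorems.
Part (2) is due to Bowditch~\cite{Bow} in the compact case.

\begin{thm}[{Alexander, Kapovitch, and Petrunin~\cite[Chapter 9]{AKP}}]
\label{thm:akp}
Let $Y$ be a complete, locally $\CAT(1)$ length space.
\begin{enumerate}
\item For each $y \in Y$, there are a complete $\CAT(1)$ length space $B$, a point $\hat y \in B$,
and a locally distance-preserving map $B \to Y$ sending $\hat y$ to $y$,
such that every path from $y$ of length less than $\pi/2$ has a unique lift starting at $\hat y$.
\item If every short loop in $Y$ is null-homotopic through short loops, then $Y$ is $\CAT(1)$.
\end{enumerate}
\end{thm}

\begin{prop}
\label{prop:criterion}
Let $d_\nu$, for $\nu_0 \leq \nu < 1$, be complete, locally $\CAT(1)$ length metrics
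on a simply connected space $Y$.
Suppose that they are non-increasing in $\nu$ and vary continuously in the bi-Lipschitz sense.
Suppose also that $d_\nu \leq \epsilon(\nu) \, d_{\nu_0}$, where $\epsilon(\nu) \to 0$ as $\nu \to 1$.
Then $(Y, d_{\nu_0})$ is $\CAT(1)$.
\end{prop}
\begin{proof}
Let $\gamma \colon S^1 \to Y$ have $d_{\nu_0}$-length $\ell < 2\pi$.
Its $d_\nu$-length is at most $\ell$ for every $\nu$.
Consider the homotopies $H \colon S^1 \times [0,1] \to Y$ from a constant loop to $\gamma$,
and call the paths $H(x, \cdot)$ their tracks.
Let $R(\nu)$ be the infimum over $H$ of the supremum of the $d_\nu$-lengths of the tracks.
It is finite, since the tracks of any such homotopy can be replaced by broken geodesics
using a fine subdivision of $[0,1]$.
By the assumptions, $R$ is continuous, and $R(\nu) \to 0$ as $\nu \to 1$.

Suppose that $R(\nu) < \pi/2$.
Take $H$ whose tracks are shorter than $\pi/2$,
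and apply Theorem~\ref{thm:akp}(1) at their common initial point.
By the lifting property, the map $B \to Y$ is a local homeomorphism
on the open ball of radius $\pi/2$ about $\hat y$.
Hence the lifted tracks form a continuous homotopy,
and $\gamma$ lifts to a loop $\hat\gamma$ in $B$ of the same length.
Choose two points dividing $\hat\gamma$ into halves.
By spherical comparison, $\hat\gamma$ lies within distance $\ell/4$ of their midpoint.
Joining $\hat\gamma$ to this midpoint by geodesics and projecting to $Y$,
we obtain $R(\nu) \leq \ell/4$.

Thus $R$ takes no value in the non-empty interval $(\ell/4, \pi/2)$.
By continuity, $R(\nu_0) \leq \ell/4$.
Hence $\gamma$ lifts to a short loop in a $\CAT(1)$ space also for $\nu = \nu_0$.
By Reshetnyak's majorization theorem, the lift is null-homotopic through short loops,
and so is $\gamma$.
Now apply Theorem~\ref{thm:akp}(2).
\end{proof}

We can now prove the theorems stated in the introduction.

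\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $\widetilde W_\mu$ is $\CAT(0)$ for all $W$ and $\mu$,
including the symmetric subspaces, by induction on $\dim W$.
The case of dimension zero is trivial.
Let $\mu = \nu_0 m$.
By the induction hypothesis and Proposition~\ref{prop:local},
the spaces $\widetilde S_{\nu m}$ are locally $\CAT(1)$ and simply connected for all $\nu \in [\nu_0, 1)$.
The maps $\varphi_{\nu \nu_0}$ of Theorem~\ref{thm:contraction} lift to the universal covers,
and extend to bi-Lipschitz homeomorphisms of the completions.
Pulling back the metrics, we obtain a family of metrics on $\widetilde S_\mu$
to which Proposition~\ref{prop:criterion} applies.
Hence $\widetilde S_\mu$ is $\CAT(1)$, and $\widetilde W_\mu$ is $\CAT(0)$.
In a $\CAT(0)$ space, a local geodesic is the unique geodesic between its endpoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
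Fix $m$, and let $\nu \to 0$.
Put $g'_\nu = g_\nu / (\pi \nu)$, and let $g'_0$ be the constant metric $Q_m$.
For $i \neq j$, the moments of the Dirichlet distribution satisfy
\[
\E [ t_i t_j ] = \frac{\nu \, m_i m_j}{1 + \nu}, \qquad
\E [ (t_i t_j)^\beta ]
= \frac{\Gamma(\nu) \Gamma(\mu_i + \beta) \Gamma(\mu_j + \beta)}
{\Gamma(\mu_i) \Gamma(\mu_j) \Gamma(\nu + 2\beta)}
= (1 + o(1)) \, \nu \, m_i m_j .
\]
We also have $t_i t_j |z_i - z_j|^2 \leq Q_t(z) \leq \max_{k,l} |z_k - z_l|^2$.
Thus (\ref{eq:compare}) gives
\begin{align*}
g'_\nu & \geq (1 - o(1)) \, g'_0 \quad \text{uniformly on bounded subsets of } V^\circ, \\
g'_\nu & \leq (1 + o(1)) \, g'_0 \quad \text{uniformly on compact subsets of } V^\circ .
\end{align*}
Hence the length metrics on the universal cover of $W^\circ$ converge pointwise.
Indeed, the second estimate bounds the length of any fixed path from above.
The first bounds the length of every path from below, up to its first exit from a large ball.

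The $\CAT(0)$ four-point condition passes to pointwise limits and to completions.
A complete length space satisfying it is $\CAT(0)$ by \cite[II.1.11]{BH}.
Therefore the completed universal cover of $(W^\circ, Q_m)$ is $\CAT(0)$.

For (1), normalize $\sum_j m_j = 1$.
Then $\C^k$ is the orthogonal product of $\C$ and $(V, Q_m)$.
For (2), take a symmetric subspace $W$.
Then $W^\circ$ is the complement of the given arrangement,
and the weights can be chosen so that $Q_m|_W$ is a multiple of the given metric.
With equal $m_j$, case (1) gives the type $A$, and case (2) for $q = 2$ gives the type $B$.
\end{proof}

Let $G$ be a finite Coxeter group acting essentially on a Euclidean space $E$,
and let $K$ be a closed chamber.
Let $\Lambda$ be the associated Artin group.
For $x \in K$, let $\Lambda_x$ be the subgroup generated by the standard generators whose walls contain $x$.
Form the piecewise Euclidean cone
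\[
(\Lambda \times K) / \sim, \qquad
(\lambda, x) \sim (\lambda', x) \ \text{ if } \ \lambda^{-1} \lambda' \in \Lambda_x .
\]
Its unit sphere is the \textit{spherical Deligne complex}.

\begin{proof}[Proof of Theorem~\ref{thm:deligne}]
Let $G$ have type $A_n$ or $B_n$.
Let $Y$ be the ramification of its arrangement in $E \otimes \C$,
and let $Y_E \subset Y$ be the preimage of $E$.
By Theorem~\ref{thm:flat}, the space $Y$ is $\CAT(0)$.

For $0 < s \leq 1$, the maps $x + \sqrt{-1} \, y \mapsto x + \sqrt{-1} \, s y$
are $1$-Lipschitz and preserve the complement of the arrangement.
They lift to $1$-Lipschitz maps $T_s$ of $Y$ with $T_1 = \mathrm{id}$.
As $s$ varies, a point over $x + \sqrt{-1} \, y$ moves with speed at most $|y|$.
Hence $T_s$ converges as $s \to 0$ to a $1$-Lipschitz retraction of $Y$ onto $Y_E$.
Therefore $Y_E$ is convex, and so it is $\CAT(0)$.

By Brieskorn's theorem~\cite{Br},
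$\Lambda$ is the fundamental group of the quotient by $G$ of the complement of the arrangement.
So $\Lambda$ acts on $Y$, and $Y_E / \Lambda = E/G = K$.
The closure of a lift of the open chamber is a strict fundamental domain for $Y_E$.
The stabilizer of its point $x$ is the image of the local fundamental group at $x$,
which is $\Lambda_x$ by Brieskorn's theorem for the stabilizer of $x$ in $G$.
This gives a $1$-Lipschitz bijection from $(\Lambda \times K)/\sim$ to $Y_E$.
Each point of $Y_E$ has a conical neighborhood in which every radial segment lies in a lifted chamber.
Hence the inverse map does not increase the lengths of paths, and the bijection is an isometry.
By Berestovskii's theorem, the spherical Deligne complex is $\CAT(1)$.

For the second assertion, we use the following results of \cite{CD}.
The spherical Deligne complex of type $I_2(m)$ is $\CAT(1)$.
The Moussong metric is $\CAT(0)$ if the spherical Deligne complexes
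of all the standard parabolic subgroups of finite type are $\CAT(1)$.
The spherical Deligne complex of a product is the spherical join of those of the factors,
and a join of $\CAT(1)$ spaces is $\CAT(1)$.
Hence the second assertion follows from the first.
\end{proof}

\end{document}
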